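\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\vTor}{vTor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\tfr}{\mathfrak{t}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}
\begin{abstract}
The torsion order of a rationally connected variety is the least multiple of its diagonal that decomposes.
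We determine it for very general complex threefolds fibred over $\Pp^1$ in del Pezzo surfaces of degree $3$, $2$ and $1$.
Outside finitely many families it equals $6$, $12$ and $60$, the Dynkin index of $\mathrm{E}_6$, $\mathrm{E}_7$ and $\mathrm{E}_8$.
In degree $1$ only the double Veronese cone is left out.
For the upper bound we show that $60$ annihilates the zero-cycles of degree zero on every geometrically rational surface over every field.
For the lower bound we construct rationally connected threefolds whose Brauer groups are cyclic of order $3$, $4$ and $5$.
\end{abstract}

\title{Torsion orders of del Pezzo fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
Since the work of Voisin \cite{Vo} and of Colliot-Th\'el\`ene and Pirutka \cite{CP}, the diagonal has been a principal source of obstructions to stable rationality.
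For a smooth projective rationally connected complex variety $X$ and a point $p\in X$, there is a least integer $N\geq 1$ such that
\begin{equation*}
N\Delta_X=N(X\times p)+Z \quad\text{in } \CH^{\dim X}(X\times X),
\end{equation*}
where $Z$ is supported over a proper closed subset of the first factor.
This is the \emph{torsion order} $\Tor(X)$ (\cite{CL}, \cite{Kah}).
It is a stable birational invariant, it annihilates $\Br(X)\cong H^3(X,\Z)_{\tors}$, and it divides the degree of every unirational parametrization of $X$.
For the very general member of most families of non-rational Fano threefolds and del Pezzo fibrations one knows that $\Tor(X)>1$ (\cite{HT}, \cite{KO}).
In this paper we find its exact value for del Pezzo fibrations of degree $d\leq 3$.

Put $F=\C(t)$. A del Pezzo surface of degree $d=3,2,1$ over $F$ has an equation
\begin{equation}\label{eq:dP}
f_3=0,\qquad y^2=f_4,\qquad y^2=x^3+f_4x+f_6
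\end{equation}
in $\Pp^3$, $\Pp(1,1,1,2)$, $\Pp(1,1,2,3)$ respectively.
Here $f_m$ is a form of degree $m$ in $x_0,\dots,x_d$ with coefficients in $\C[t]$.
A \emph{weight} is a tuple
\begin{equation*}
w=(w_0\geq\dots\geq w_d),\qquad w_i\in\tfrac1d\Z,\quad w_i-w_j\in\Z .
\end{equation*}
Let $V(w)$ be the space of equations $f$ as in (\ref{eq:dP}) in which each monomial $x_0^{i_0}\cdots x_d^{i_d}$ of $f_m$ has a coefficient of degree at most $\sum_j i_jw_j$.
The coefficient is zero if this number is negative.
We write $S_f$ for the surface defined by $f$.
If $S_f$ is smooth, $X_f\to\Pp^1$ denotes any smooth projective threefold with generic fibre $S_f$.

We call $w$ \emph{admissible} if $S_f$ is smooth and of Picard number one over $F$ for some $f\in V(w)$.
The spaces $V(w)$ are the usual families of hypersurfaces in weighted projective bundles over $\Pp^1$.
Every smooth Mori fibration over $\Pp^1$ in del Pezzo surfaces of degree $d\leq3$ belongs to an admissible one (\cite{Gr}, \cite{BCZ}, \cite{KO}).
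For example, the hypersurfaces of bidegree $(m,3)$ in $\Pp^1\times\Pp^3$ have $w_i=m/3$.
We call $f\in V(w)$ \emph{very general} if its complex coefficients are algebraically independent over $\Q$.
Finally, let
\begin{equation*}
n_3=6,\qquad n_2=12,\qquad n_1=60
\end{equation*}
be the Dynkin index of $\mathrm{E}_{9-d}$, i.e. the least common multiple of the coefficients of its highest root.
Our main result is proved in Section \ref{s:tor}:

\begin{thm}\label{thm:main}
Let $d\in\{1,2,3\}$, let $w$ be an admissible weight and let $f\in V(w)$ be very general.
\begin{enumerate}[label=\roman*)]
\item If $w_0\geq5$, then $\Tor(X_f)=n_d$. This covers all but finitely many admissible weights.
\item If $d=1$, then $\Tor(X_f)=60$ for every $w\neq(1,0)$. For $w=(1,0)$ the torsion order is a multiple of $6$ and a divisor of $60$.
\end{enumerate}
\end{thm}

Some exceptions are necessary in i), since hypersurfaces of bidegree $(1,3)$ are rational.
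The weight $(1,0)$ corresponds to the double Veronese cone, as the substitution $x_2=tx_0$ shows.
We do not determine the torsion order in the finitely many remaining families.

\begin{cor}\label{cor:main}
Let $X=X_f$ be as in Theorem \ref{thm:main}, with $w_0\geq 5$, or with $d=1$ and $w\neq(1,0)$.
\begin{enumerate}[label=\roman*)]
\item The degree of every dominant rational map $\Pp^3\dashrightarrow X$ is divisible by $n_d$. If $d=3$, the least such degree is exactly $6$.
\item $X$ is not stably birational to a conic bundle over a rational variety of any dimension, nor to a del Pezzo fibration of degree $>d$ over $\Pp^1$.
\end{enumerate}
\end{cor}

The proof has two ingredients.
The first gives the upper bound. It concerns the group $A_0(S)$ of zero-cycles of degree zero modulo rational equivalence.

\begin{thm}\label{thm:A0}
Let $k$ be any field. If $S$ is a del Pezzo surface of degree $d\leq3$ over $k$, then $n_d\cdot A_0(S)=0$.
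For every smooth projective geometrically rational surface $S$ over $k$ one has $60\cdot A_0(S)=0$.
\end{thm}

The case $d=3$ is classical. Theorem \ref{thm:main} shows that none of these constants can be lowered.
The second ingredient is a supply of special members of $V(w)$ with large Artin--Mumford invariant.
We obtain them by twisting the semi-universal deformation of a simple singularity over $\Pp^1$, in one case together with a graph automorphism.
The monodromy is chosen so that the vanishing cycles span a non-primitive sublattice of the Picard lattice.
In particular:

\begin{thm}\label{thm:Br}
For $2\leq n\leq6$ there is a smooth projective rationally connected complex threefold $X$ with $H^3(X,\Z)_{\tors}\cong\Z/n\Z$.
For $n\leq4$ it can be chosen unirational.
\end{thm}

\subsection{Relation to other works}
The closest result is that of Krylov and Okada \cite{KO}.
By reduction to positive characteristic, they prove that very general smooth del Pezzo fibrations of degree $\leq3$ are not stably rational, apart from two families.
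Hassett and Tschinkel \cite{HT} treat degree $4$ and Fano threefolds, including the double Veronese cone.
Lower bounds for torsion orders of hypersurfaces and complete intersections are given in \cite{CL}, \cite{Sc2}, \cite{LS}, \cite{LZ}.
The case $n=2$ of Theorem \ref{thm:Br} is due to Artin and Mumford \cite{AM}.
Brauer classes on fourfolds fibred in del Pezzo surfaces of degree $3$ and $2$ are constructed in \cite{Pi} and \cite{Li}.

For surfaces over non-closed fields, Manin \cite[\S29]{Ma} bounds the degree of a parametrization from below by Galois cohomology.
Given a suitable rational point, he also finds parametrizations of degree $6$ for $d=3$ and $24$ for $d=2$.
For the relation between $A_0(S)$ and the Picard lattice see \cite{Bl} and \cite{Gi}.
The numbers $n_d$ appear in Kanev's work \cite{Kan} as exponents of Prym--Tyurin varieties.

We use several known techniques.
Computing cycles on the square of a generic surface from the universal family is the method of the Franchetta property, cf. \cite{FLV}.
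Schreieder \cite{Sc1} showed that the singularities of a degeneration need not be controlled if the unramified class vanishes above them.
Our vertical torsion order is a variant of the relative torsion order of \cite{LS}.
Threefolds obtained by twisting deformations of simple singularities over a curve go back to Szendr\H{o}i \cite{Sz} and to Diaconescu, Donagi and Pantev \cite{DDP}.
Beck \cite{Be} constructs them from Slodowy slices together with an action of graph automorphisms.
Our choice of monodromy corresponds to the endoscopic strata of a Hitchin base \cite{Ng}.
Related Galois actions occur on the unirational surfaces of \cite{CLOP}.

\subsection{Outline}
Section \ref{s:prep} proves Theorem \ref{thm:A0} and collects what we need on Picard lattices and simple singularities.
In Section \ref{s:twist} we construct del Pezzo surfaces over $F$ with prescribed monodromy and with equations of bounded degree.
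Section \ref{s:tor} computes their Brauer groups and proves the remaining statements.
Appendix \ref{a:weights} describes the admissible weights, and Appendix \ref{a:four} contains the one explicit lattice computation.

\section{Preparations on surfaces}\label{s:prep}
\subsection{Zero-cycles}
A \emph{root} on a del Pezzo surface $S$ is a class $\alpha$ in its geometric Picard lattice with $\alpha^2=-2$ and $\alpha\cdot K_S=0$.
If $S$ has degree $d\in\{1,2\}$ and $\ell$ runs over its exceptional curves, then
\begin{equation}\label{eq:casimir}
\sum_\ell(\ell\cdot\alpha)^2=2n_d .
\end{equation}
Indeed, for $d=2$ each of the values $\ell\cdot\alpha=\pm1$ occurs $12$ times and the other values are zero.
For $d=1$ the classes $\ell+K_S$ are the roots of $\mathrm{E}_8$, so the sum is $2\cdot4+112$.

Let $k$ be a field of characteristic zero and $d\in\{1,2\}$.
Let $B$ be the affine space of all equations (\ref{eq:dP}) with coefficients in $k$, and let $S$ be the generic surface, defined over $k(B)$.
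The anticanonical curve $D=\{x_0=0\}\subset S$ is smooth and geometrically integral.
The Galois invariant cycle $\sum_\ell\ell\times\ell$ defines a class $\Lambda\in\CH^2(S\times S)$.

\begin{prop}\label{p:generic}
There are cycles $Z_1$ on $D\times S$ and $Z_2$ on $S\times D$ such that
\begin{equation}\label{eq:relation}
n_d\Delta_S+\Lambda=Z_1+Z_2\quad\text{in }\CH^2(S\times S).
\end{equation}
Moreover, $n_d\cdot A_0(S_L)=0$ for every field extension $L$ of $k(B)$.
\end{prop}
\begin{proof}
The surface $S^\circ=S\setminus D\subset\A^3$ has an equation $y^2=\varphi(z)$, where $z=(x_1,x_2)$ if $d=2$ and $z=(x_1,x)$ if $d=1$.
In both cases $B$ is stable under adding to $\varphi$ a polynomial of degree $\leq1$ in $z$.

We first show that the diagonal generates $\CH^2(S^\circ\times S^\circ)$. Consider
\begin{equation*}
\mathcal{T}=\{(\varphi,y,z,y',z')\in B\times\A^6~|~z\neq z',\ y^2=\varphi(z),\ y'^2=\varphi(z')\}.
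\end{equation*}
Two distinct points $z,z'$ impose independent affine linear conditions on $\varphi$.
Hence $\mathcal{T}$ is an affine bundle over an open subset of $\A^6$, and $\CH^2(\mathcal{T})=0$.
Restriction to the generic fibre of $\mathcal{T}\to B$ is surjective on Chow groups.
So $\CH^2$ of the open subset $\{z\neq z'\}\subset S^\circ\times S^\circ$ vanishes.
Its complement is the union of the diagonal and the graph of $y\mapsto-y$.
The sum of these two surfaces is the flat pullback of the diagonal of $\A^2$, and is therefore rationally trivial.
The claim follows from the localization sequence.

Consequently $m\Delta_S+\Lambda=Z_1+Z_2$ for some $m\in\Z$, with supports as required.
To find $m$, pass to an algebraic closure and intersect with $\alpha\times\alpha$ for a root $\alpha$.
The restriction of $\alpha$ to the integral curve $D$ has degree zero, so $Z_1$ and $Z_2$ contribute nothing.
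By (\ref{eq:casimir}) we get $-2m+2n_d=0$, which proves (\ref{eq:relation}).

Let (\ref{eq:relation}) act on $A_0(S_L)$, from the first factor to the second.
The cycles $\Lambda$ and $Z_1$ lie over curves in the first factor, so they act as zero by the moving lemma.
The action of $Z_2$ factors through a map $A_0(S_L)\to\Pic(D_L)$ which is compatible with field extensions.
This map vanishes, because $A_0(S_{\bar L})=0$ and $\Pic(D_L)\to\Pic(D_{\bar L})$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A0}]
Let $\mathcal{S}$ be a smooth projective surface over a complete discrete valuation ring $R$.
The specialization map \cite[\S20.3]{Fu} from $\CH_0$ of the generic fibre to $\CH_0$ of the special fibre preserves degrees.
It is surjective: lifting a regular system of parameters at a closed point of the special fibre gives a finite flat local $R$-scheme in $\mathcal{S}$ which reduces to that point.
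Hence it is surjective on $A_0$.

Let $S$ have degree $d\in\{1,2\}$.
If $\operatorname{char}k=0$, lift its equation to $k[[\tau]]$ with coefficients that are algebraically independent over $k$, and apply Proposition \ref{p:generic} to the generic fibre.
If $\operatorname{char}k>0$, then $S$ lifts to a Cohen ring of $k$, because $H^2(S,T_S)=0$ and $-K_S$ is ample.
This reduces us to the previous case.

The torsion order of a Fano complete intersection of multidegree $(d_1,\dots,d_r)$ over any field divides $\prod d_i!$ (Ro\u{\i}tman, see \cite[Proposition 5.2]{CL}).
So $6$ annihilates $A_0(S)$ if $d=3$, and $4$ does if $d=4$.
A del Pezzo surface of degree $d\geq5$ is rational over every field over which it has a point \cite[Theorem 2.1]{VA}.
Hence $A_0(S)$ is annihilated by the degree of any zero-cycle, in particular by $c_1^2+c_2=12$.

The group $A_0$ is a birational invariant \cite[Example 16.1.11]{Fu}.
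By the classification of minimal geometrically rational surfaces \cite{Is}, it remains to treat a conic bundle $\pi:S\to C$ over a smooth curve of genus zero.
Consider the class $2\Delta_S+\mathrm{pr}_2^*K_S\cdot[S\times_CS]$.
Over the generic point of the first factor it comes from a divisor of degree zero on a smooth conic, so it vanishes there.
Hence it acts as zero on $\CH_0(S)$, that is, $2\zeta=-K_S\cdot\pi^*\pi_*\zeta$ for all $\zeta\in\CH_0(S)$.
Since $A_0(C)=0$, we get $2\cdot A_0(S)=0$.
\end{proof}

\subsection{Involutions of the Picard lattice}
Let $P$ be the geometric Picard lattice of a del Pezzo surface. It is unimodular.
A root $\alpha$ defines the reflection $s_\alpha(\xi)=\xi+(\xi\cdot\alpha)\alpha$.
We call an involution $g$ of $P$ \emph{primitive} if $g=s_{\beta_1}\cdots s_{\beta_k}$ for pairwise orthogonal roots $\beta_i$ which span a primitive sublattice $M_g\subset P$.
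Every reflection is primitive.

\begin{lem}\label{l:H1}
Let $\Gamma$ be generated by primitive involutions $g_1,\dots,g_m$, and put $M=\sum_jM_{g_j}$. Then
\begin{equation*}
H^1(\Gamma,P)\cong\Hom\big((P/M)_{\tors},\Q/\Z\big).
\end{equation*}
In particular, $H^1(\langle g\rangle,P)=0$ for a primitive involution $g$.
\end{lem}
\begin{proof}
For $\xi\in P\otimes\Q$ and $g$ as above we have $g\xi-\xi=\sum_i(\xi\cdot\beta_i)\beta_i$.
By primitivity, this lies in $P$ if and only if all $\xi\cdot\beta_i$ are integers.
Identifying $P$ with its dual, we obtain
\begin{equation*}
(P\otimes\Q)^\Gamma=\Hom(P/M,\Q),\qquad(P\otimes\Q/\Z)^\Gamma=\Hom(P/M,\Q/\Z).
\end{equation*}
Since $\Gamma$ is finite, $H^1(\Gamma,P)$ is the cokernel of the map between these groups.
\end{proof}

\subsection{Simple singularities}\label{ss:simple}
We use five families of complex surfaces with parameters $a_j$:
\begin{align}
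y^2={}&x^3+x_0x_1^5+x\,(a_2x_0x_1^3+a_8x_0^2x_1^2+a_{14}x_0^3x_1+a_{20}x_0^4)\tag{$\mathrm{E}_8$}\label{E8}\\
&+a_{12}x_0^3x_1^3+a_{18}x_0^4x_1^2+a_{24}x_0^5x_1+a_{30}x_0^6,\notag\\
y^2={}&x_0x_2^3+x_1^3x_2+a_2x_0x_1x_2^2+a_6x_0^2x_2^2+a_8x_0^2x_1x_2\tag{$\mathrm{E}_7$}\label{E7}\\
&+a_{10}x_0^2x_1^2+a_{12}x_0^3x_2+a_{14}x_0^3x_1+a_{18}x_0^4,\notag\\
y^2={}&x_0x_2^3+x_1^4+a_2x_0x_1^2x_2+a_5x_0^2x_1x_2+a_6x_0^2x_1^2\tag{$\mathrm{E}_6$}\label{E6}\\
&+a_8x_0^3x_2+a_9x_0^3x_1+a_{12}x_0^4,\notag\\
0={}&x_0x_3^2+x_1^2x_3+x_2^3+a_2x_0x_2x_3+a_5x_0x_1x_2+a_6x_0^2x_3\tag{$\mathrm{E}_6'$}\label{E6c}\\
&+a_8x_0^2x_2+a_9x_0^2x_1+a_{12}x_0^3,\notag\\
0={}&x_0x_3^2+x_1^3+x_2^3+a_2x_0x_1x_2+a_4x_0^2x_1+a_4'x_0^2x_2+a_6x_0^3.\tag{$\mathrm{D}_4$}\label{D4}
\end{align}
Their degrees are $d=1,2,2,3,3$.
Each family is $\C^*$-equivariant if $a_j$ has weight $j$, $x_0$ has weight $0$, and
\begin{itemize}
\item $(x_1,x,y)$ has weights $(6,10,15)$ in \eqref{E8};
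\item $(x_1,x_2,y)$ has weights $(4,6,9)$ in \eqref{E7} and $(3,4,6)$ in \eqref{E6};
\item $(x_1,x_2,x_3)$ has weights $(3,4,6)$ in \eqref{E6c} and $(2,2,3)$ in \eqref{D4}.
\end{itemize}
On the chart $x_0=1$, the monomials multiplying the parameters form a basis of the Jacobi ring of the central fibre.
So this chart is the semi-universal deformation of the simple singularity which names the family.

Let $Q$ be the root lattice of this singularity, $r$ its rank, $W$ its Weyl group and $\tfr=Q\otimes\C$.
Let $\tfr^{reg}\subset\tfr$ be the complement of the root hyperplanes.
We use the following results of Brieskorn and Slodowy (\cite[\S8.7]{Sl1}, \cite[\S4]{Sl2}).
\begin{enumerate}[label=\alph*)]
\item The parameter space is isomorphic to $\tfr/W$ in such a way that $a_j$ becomes a homogeneous invariant of degree $j$. The affine surfaces are smooth over $\tfr^{reg}/W$.
\item Over $\tfr^{reg}/W$, their second homology groups form the local system $(\tfr^{reg}\times Q)/W$. Roots have self-intersection $-2$.
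\end{enumerate}
For the $W$-equivariant identification of $\tfr$ with the complex cohomology of a fibre see also \cite{Ya} and \cite[Corollary 1]{Be}.

In each family the anticanonical curve $D=\{x_0=0\}$ is independent of the parameters.
Its only singular point is the coordinate point of $x_d$.
There the monomial $x_0x_1^5$, $x_0x_2^3$ or $x_0x_3^2$ makes the surface smooth.
Pulling back to $\tfr^{reg}$ therefore gives a smooth projective family $\tilde{\mathcal{S}}\to\tfr^{reg}$ of del Pezzo surfaces.

For a fibre $S$ with Picard lattice $P$, the sequence $H_2(S\setminus D)\to H_2(S)\to H^2(D)$ is exact.
As $Q$ is non-degenerate, this identifies $Q$ with the orthogonal complement in $P$ of the components of $D$.
In particular, $Q\subset P$ is primitive.
We let $W$ act on $P$ through the reflections $s_\alpha$.

In the family \eqref{E6} we put $\hat W=W\times\langle\iota\rangle$.
Here $\iota$ is the Geiser involution of $P$, which is induced by $y\mapsto-y$ and equals $-1$ on $K_S^\perp$.
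In the other families we put $\hat W=W$.
In all cases $\hat W$ acts on $P$ and preserves $Q$, so it acts on $\tfr$.

\begin{lem}\label{l:action}
The Picard lattices of the fibres of $\tilde{\mathcal{S}}\to\tfr^{reg}$ form a constant local system.
The action of $\hat W$ on $\tfr^{reg}$ lifts to an action on $\tilde{\mathcal{S}}$ which induces the given action on $P$.
Here $W$ acts trivially on the coordinates of the surface, and $\iota$ changes the signs of $x_1$ and $y$.
\end{lem}
\begin{proof}
The space $P\otimes\Q$ is spanned by $Q$ and the components of $D$.
These components are constant in the family, so all statements about $W$ follow from b).
The connected group $\C^*$ acts on $\tilde{\mathcal{S}}$, commutes with $W$ and acts trivially on $P$.
In the family \eqref{E6}, the element $-1\in\C^*$ acts as $-1$ on $\tfr$, changes the sign of $x_1$ and fixes the other coordinates.
Its composition with $y\mapsto-y$ is the required lift of $\iota$.
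\end{proof}

\section{Del Pezzo fibrations with prescribed monodromy}\label{s:twist}
For $v\in\Pp^1(\C)$ let $F_v$ be the completion of $F$ at $v$.
We call a del Pezzo surface $S$ over $F$, with geometric Picard lattice $P$, \emph{locally acyclic} if $H^1(F_v,P)=0$ for all $v$.
Since $P$ is torsion free, $H^1(F,P)$ is the cohomology of the finite monodromy group, and $H^1(F_v,P)$ is that of the inertia group at $v$.
We now construct locally acyclic surfaces with $H^1(F,P)\neq0$.

\subsection{Twisting}
\begin{prop}\label{p:twist}
Fix one of the families of Section \ref{ss:simple}.
Let $g_1,\dots,g_m\in\hat W$ be primitive involutions, at most one of which lies outside $W$.
Let $\Gamma$ be the group they generate, put $M=\sum_jM_{g_j}$, and assume
\begin{equation}\label{eq:codim}
\tfr^\Gamma=0,\qquad\sum_j\codim\tfr^{g_j}=r .
\end{equation}
Then there is a locally acyclic del Pezzo surface $S$ over $F$ such that $H^1(F,P)$ is dual to $(P/M)_{\tors}$.
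If $\Gamma\subset W$, then $S$ is given by the equation of the family, with $a_j\in\C[t]$ of degree $\leq j$.
Otherwise it is given by
\begin{equation}\label{eq:folded}
\begin{aligned}
y^2={}&x_0x_2^3+b_2x_1^4+b_4x_0x_1^2x_2+b_8x_0^2x_1x_2+b_{10}x_0^2x_1^2\\
&+b_{12}x_0^3x_2+b_{14}x_0^3x_1+b_{18}x_0^4,
\end{aligned}
\end{equation}
with $b_j\in\C[t]$ of degree $\leq j$.
\end{prop}
\begin{proof}
By Riemann's existence theorem there is a connected $\Gamma$-cover $\pi:C\to\Pp^1$, branched over $2m$ points of $\A^1$, with local monodromies
\begin{equation*}
g_1,g_1,g_2,g_2,\dots,g_m,g_m .
\end{equation*}
Consider the vector bundle $\mathcal{V}=(\pi_*\Oo_C\otimes\tfr)^\Gamma$ of rank $r$.
At a ramification point whose stabilizer is conjugate to $\langle g_j\rangle$, the cokernel of $\pi^*\mathcal{V}\to\Oo_C\otimes\tfr$ has length $\codim\tfr^{g_j}$.
The $j$-th pair of branch points has $|\Gamma|$ preimages, so (\ref{eq:codim}) gives $\deg\mathcal{V}=-r$.
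Since $H^0(\Pp^1,\mathcal{V})=\tfr^\Gamma=0$, we conclude that $\mathcal{V}\cong\Oo(-1)^{r}$.

Thus $\mathcal{V}(\infty)$ is globally generated.
Its general section is a $\Gamma$-equivariant rational map $\phi:C\dashrightarrow\tfr^{reg}$.
As a map to $\tfr$, it is regular over $\A^1$ and has at most simple poles over $\infty$.
Let $S$ be the generic fibre of the quotient $\phi^*\tilde{\mathcal{S}}/\Gamma$, taken over a dense open subset of $\Pp^1$.
By Lemma \ref{l:action}, the Galois action on its Picard lattice is the action of $\Gamma=\mathrm{Gal}(C/\Pp^1)$ on $P$.
Each non-trivial inertia group is conjugate to some $\langle g_j\rangle$.
The statements about $H^1$ now follow from Lemma \ref{l:H1}.

It remains to find the equation.
The function $a_j=a_j\circ\phi$ on $C$ is regular over $\A^1$ and has poles of order $\leq j$ over $\infty$.
If $\Gamma\subset W$, it is invariant, hence a polynomial in $t$ of degree $\leq j$.

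Otherwise $C/(\Gamma\cap W)$ is a double cover $s^2=c(t)$ with $\deg c=2$.
The elements of $\Gamma\setminus W$ multiply $a_j$ by $(-1)^j$ and change the signs of $s$, $x_1$ and $y$.
Multiply \eqref{E6} by $c^3$ and pass to the invariant coordinates $(x_0,\,sx_1,\,cx_2,\,csy)$.
The result is (\ref{eq:folded}) with
\begin{equation*}
(b_2,b_4,b_8,b_{10},b_{12},b_{14},b_{18})=(c,\ ca_2,\ csa_5,\ c^2a_6,\ c^2a_8,\ c^2sa_9,\ c^3a_{12}).
\end{equation*}
These functions are invariant, and their pole orders give the stated degrees.
\end{proof}

\begin{ex}\label{ex:node}
Delete from the extended Dynkin diagram of $Q$ a node whose coefficient in the highest root is $n$.
The remaining $r$ roots span a sublattice $M$ with $Q/M\cong\Z/n\Z$, and their reflections satisfy (\ref{eq:codim}).
As $Q\subset P$ is primitive, Proposition \ref{p:twist} gives a locally acyclic surface with $H^1(F,P)\cong\Z/n\Z$.
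This applies to
\begin{equation*}
\begin{array}{c|c|c|c|c}
\text{family}&\mathrm{D}_4&\mathrm{E}_6,\ \mathrm{E}_6'&\mathrm{E}_7&\mathrm{E}_8\\ \hline
n&2&2,3&2,3,4&2,3,4,5,6
\end{array}
\end{equation*}
\end{ex}

\begin{ex}\label{ex:four}
There is a locally acyclic surface (\ref{eq:folded}) with $\deg b_j\leq j$ and $H^1(F,P)\cong\Z/4\Z$.
The required involutions are given in Appendix \ref{a:four}.
\end{ex}

\subsection{A diagonal cubic}
\begin{lem}\label{l:diagonal}
Put $q=t(t^3-1)$. The cubic surface
\begin{equation}\label{eq:diagonal}
x_0x_3^2+tx_1^3+x_2^3+q^2x_0^3=0
\end{equation}
over $F$ is smooth and locally acyclic, and $H^1(F,P)$ has an element of order $3$.
\end{lem}
\begin{proof}
Consider a diagonal cubic surface with coefficients $(a,b,c,e)$ over a field containing $\C$.
By \cite[Proposition 1]{CKS}, the first Galois cohomology of its Picard lattice is zero if one of $ab/ce$, $ac/be$, $ae/bc$ is a cube.
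Otherwise it is $\Z/3\Z$ or $(\Z/3\Z)^2$.

With $u_\pm=qx_0\pm x_3/\sqrt3$, equation (\ref{eq:diagonal}) becomes $u_+^3+u_-^3+2q\,(tx_1^3+x_2^3)=0$.
Up to inversion and constants, the three ratios are $t$, $t$ and $tq^2=t^3(t^3-1)^2$.
None of them is a cube in $F$.
However, $t$ is a cube in $F_v$ for $v\neq0,\infty$, and $tq^2$ is a cube in $F_0$ and in $F_\infty$.
\end{proof}

\subsection{Elliptic version}
In degree $1$ we obtain equations of smaller degree if we replace the cuspidal curve $D$ by a smooth one.
Fix an elliptic curve $E:y^2=x^3+\gamma_2x+\gamma_3$ without complex multiplication, and consider (\ref{eq:dP}) with
\begin{equation}\label{eq:elliptic}
f_4=\gamma_2x_1^4+\sum_{i=2}^4c_ix_0^ix_1^{4-i},\qquad f_6=\gamma_3x_1^6+\sum_{i=1}^6c_i'x_0^ix_1^{6-i}.
\end{equation}
These surfaces contain $E$ as the curve $x_0=0$.
Up to rescaling $x_0$, the non-zero parameters form the weighted projective space $\mathbf{P}=\Pp(1,2,2,3,3,4,4,5,6)$.

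Let $Q$ be the $\mathrm{E}_8$-lattice and $A=Q\otimes E\cong\Hom(Q,E)$.
A marking $Q\cong K_S^\perp$, followed by restriction of line bundles to $E$, gives a point of $A$.
By a theorem of Looijenga, Pinkham and M\'erindol, this induces an isomorphism $\mathbf{P}\cong A/W$ (see \cite{Me} and \cite[\S2]{FMW}).
Over a dense open subset of $\mathbf{P}$, the quotient map $\rho:A\to\mathbf{P}$ is therefore the $W$-cover of markings.

\begin{prop}\label{p:elliptic}
Let $M\subset Q$ be a root sublattice of type $\mathrm{A}_{m_1-1}+\dots+\mathrm{A}_{m_k-1}$.
Then there is $f\in V(k,0)$ such that $S_f$ is smooth and locally acyclic, and $H^1(F,P)$ is dual to $(Q/M)_{\tors}$.
\end{prop}
\begin{proof}
Let $\Gamma=\prod_i\mathfrak{S}_{m_i}$ be the Weyl group of $M$, and put $A'=(M\oplus M^\perp)\otimes E$.
The factor $\mathrm{A}_{m-1}\otimes E\subset E^m$ consists of the tuples with sum zero.
Its quotient by $\mathfrak{S}_m$ is the linear system $|m\cdot0|\cong\Pp^{m-1}$.
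The isogeny $A'\to A$ thus induces a finite surjective morphism
\begin{equation*}
\psi:A'/\Gamma=\prod_i\Pp^{m_i-1}\times(M^\perp\otimes E)\longrightarrow\mathbf{P}.
\end{equation*}
Let $\lambda:\Pp^1\to A'/\Gamma$ be general among the maps which are linear embeddings in each projective factor and constant in the last one.
These maps are stable under a group acting transitively on $A'/\Gamma$.
So $\lambda$ meets any given dense open set and avoids any given closed subset of codimension $\geq2$.
In particular, $\psi\lambda$ avoids the points of $\mathbf{P}$ with non-trivial $\C^*$-stabilizer.
It is therefore given by polynomials $c_i,c_i'$ of degree $\leq ie$, where $e=\deg(\psi\lambda)^*\Oo(1)$.
Inserting them in (\ref{eq:elliptic}) gives $f\in V(e,0)$ with $S_f$ smooth.

A general pencil in $|m_i\cdot0|$ defines a simply branched cover $E\to\Pp^1$, whose monodromy group is $\mathfrak{S}_{m_i}$.
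For general $\lambda$, the branch loci of these $k$ covers are disjoint.
Hence the pullback of $A'\to A'/\Gamma$ is an irreducible $\Gamma$-cover $C\to\Pp^1$, and each non-trivial inertia group is generated by a reflection.
This cover gives the Galois action on the Picard lattice of $S_f$.
The statements about $H^1$ follow from Lemma \ref{l:H1}.

It remains to prove $e=k$.
Since $\mathrm{End}(E)=\Z$, the N\'eron--Severi group of $Q\otimes E$ is the group of symmetric bilinear forms on $Q$, functorially in the lattice.
Let $\Theta$ correspond to the positive definite unimodular form, so that $\Theta^8=8!$.
The class $\rho^*\Oo(1)$ is ample and $W$-invariant, hence a positive multiple of $\Theta$.
As
\begin{equation*}
(\rho^*\Oo(1))^8=\frac{|W|}{1\cdot2\cdot2\cdot3\cdot3\cdot4\cdot4\cdot5\cdot6}=8!,
\end{equation*}
it equals $\Theta$.
On $\mathrm{A}_{m-1}\otimes E\subset E^m$, the class $\Theta$ pulls back to $\sum_{j=1}^m\mathrm{pr}_j^*[0]$.
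Each of the $m_i$ projections $C\to E$ belonging to the $i$-th factor has degree $|\Gamma|/m_i$.
Therefore $e\,|\Gamma|=\Theta\cdot C=k\,|\Gamma|$.
\end{proof}

\begin{ex}\label{ex:elliptic}
Deleting nodes from the extended diagrams of $\mathrm{E}_7\subset\mathrm{E}_8$ and of $\mathrm{E}_8$ gives
\begin{equation*}
\begin{array}{c|c|c|c|c}
M&\mathrm{A}_7\subset\mathrm{E}_7&\mathrm{A}_8&\mathrm{A}_7+\mathrm{A}_1&\mathrm{A}_4+\mathrm{A}_4\\ \hline
(Q/M)_{\tors}&\Z/2\Z&\Z/3\Z&\Z/4\Z&\Z/5\Z\\ \hline
\text{weight}&(1,0)&(1,0)&(2,0)&(2,0)
\end{array}
\end{equation*}
\end{ex}

\section{Brauer groups and torsion orders}\label{s:tor}
\subsection{The vertical torsion order}
The equations of Section \ref{s:twist} define very singular members of most linear systems $V(w)$.
We therefore use an invariant which ignores finitely many fibres.

Let $S$ be a del Pezzo surface over $F$.
Spread it out to a smooth projective family $X_U\to U$ over a dense open $U\subset\A^1$.
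Consider the integers $N$ such that, after shrinking $U$,
\begin{equation}\label{eq:vertical}
N\Delta=0\quad\text{in }\CH^3(Y\times X_U)
\end{equation}
for some dense open $Y\subset X_U$.
They form a subgroup of $\Z$ which depends only on $S$.
We call its non-negative generator the \emph{vertical torsion order} $\vTor(S)$.
If $X\to\Pp^1$ is a smooth projective model of $S$, then removing the fibre through the base point $p$ shows
\begin{equation}\label{eq:vdiv}
\vTor(S)\mid\Tor(X).
\end{equation}
The definition makes sense over any algebraically closed field in place of $\C$, and it is invariant under isomorphisms of that field.
Let $R=\C[[\tau]]$ and let $\Omega$ be an algebraic closure of $\C((\tau))$.

\begin{lem}\label{l:spec}
Let $f_0$ be an equation (\ref{eq:dP}) such that $S_{f_0}$ is smooth.
\begin{enumerate}[label=\roman*)]
\item If $\tilde f$ is a lift of $f_0$ to $R[t]$, and $S_{\tilde f}$ is the resulting surface over $\Omega(t)$, then $\vTor(S_{f_0})\mid\vTor(S_{\tilde f})$.
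\item If $f_0\in V(w)$, and $f\in V(w)$ is very general, then $\vTor(S_{f_0})\mid\Tor(X_f)$.
\end{enumerate}
\end{lem}
\begin{proof}
i) The equation $\tilde f$ defines a smooth projective family $\mathcal{X}\to\mathcal{U}$ over an open subset $\mathcal{U}\subset\A^1_R$ which meets the special fibre.
A relation (\ref{eq:vertical}) for $S_{\tilde f}$ is defined over some $\C((\tau^{1/n}))$, and we replace $R$ by $\C[[\tau^{1/n}]]$.
The closure of a proper closed subset of the generic fibre of $\mathcal{U}$ or of $\mathcal{X}$ does not contain the special fibre.
After shrinking, we may therefore assume that $X_U$ is the generic fibre of $\mathcal{X}$, and that $Y$ is the generic fibre of an open $\mathcal{Y}\subset\mathcal{X}$ which meets the special fibre.
The specialization map \cite[\S20.3]{Fu} of the smooth $R$-scheme $\mathcal{Y}\times_R\mathcal{X}$ takes the diagonal to the diagonal.
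This gives (\ref{eq:vertical}) for $S_{f_0}$.

ii) Choose a lift $\tilde f\in V(w)\otimes R$ whose coefficients are algebraically independent over $\Q$.
Both $\Omega$ and $\C$ are algebraically closed and have the cardinality of the continuum.
So there is a field isomorphism $\Omega\cong\C$ which takes $\tilde f$ to $f$.
Now apply i) and (\ref{eq:vdiv}).
\end{proof}

\subsection{Brauer classes}
We refer to \cite{CS} for the standard facts on Brauer groups used below.

\begin{prop}\label{p:brauer}
Let $S$ be a locally acyclic del Pezzo surface over $F$ and $X\to\Pp^1$ a smooth projective model.
Then $\Br(X)\cong H^1(F,P)$, and the exponent of this group divides $\vTor(S)$.
\end{prop}
\begin{proof}
The fields $F$ and $F_v$ are $C_1$, and $S$ has trivial geometric Brauer group.
So the Hochschild--Serre spectral sequence gives
\begin{equation*}
\Br(S)\cong H^1(F,P),\qquad\Br(S_{F_v})\cong H^1(F_v,P)=0 .
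\end{equation*}
Let $\theta\in\Br(S)$, and let $z$ be a scheme-theoretic point of $X$ over $v\in\Pp^1(\C)$.
The fraction field of the complete regular local ring $\hat\Oo_{X,z}$ contains $F_v$ and defines a point of $S_{F_v}$.
Hence $\theta$ vanishes over this field.
Taking $z$ of codimension one, we see that $\theta$ is unramified along all components of fibres.
By purity, $\Br(X)=\Br(S)$.
For arbitrary $z$, the group $\Br(\hat\Oo_{X,z})$ injects into the Brauer group of the fraction field. Therefore
\begin{equation}\label{eq:vanish}
\theta(z)=0\in\Br(\kappa(z))\quad\text{for every point $z$ of a closed fibre.}
\end{equation}

Put $L=\C(X)$, let $\delta\in X(L)$ be the generic point and let $N=\vTor(S)$.
Restricting (\ref{eq:vertical}) to the generic point of $Y$ shows that $N\delta$ is rationally equivalent on $X_L$ to a zero-cycle supported on $(X\setminus X_U)_L$.
Apply the evaluation pairing $\CH_0(X_L)\times\Br(X)\to\Br(L)$.
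By (\ref{eq:vanish}) we get $N\theta(\delta)=0$.
Since $\theta\mapsto\theta(\delta)$ is the injection $\Br(X)\to\Br(L)$, it follows that $N\theta=0$.
\end{proof}

Recall that the $F$-points of a del Pezzo surface over $F$ are Zariski dense \cite[IV.6]{Ko}.
For $d\geq2$ such a surface is therefore unirational over $F$, and for $d=3$ it has a parametrization of degree $6$ (\cite[Theorem 29.4]{Ma}, \cite{STV}).

\begin{proof}[Proof of Theorem \ref{thm:Br}]
Apply Proposition \ref{p:brauer} to Example \ref{ex:node}.
Use the family \eqref{E7}, which has degree $2$, for $n\leq4$, and the family \eqref{E8} for $n=5,6$.
\end{proof}

\subsection{Torsion orders}
\begin{lem}\label{l:upper}
Let $X\to\Pp^1$ be a smooth projective model of a del Pezzo surface $S$ over $F$, and let $L=\C(X)$.
Every integer which annihilates $A_0(S_L)$ is divisible by $\Tor(X)$.
\end{lem}
\begin{proof}
Choose a section $\sigma:\Pp^1\to X$.
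Then $\Tor(X)$ is the order of $\delta-\sigma(0)$ in $\CH_0(X_L)$.
The fibre of $X_L$ over $t\in\Pp^1(L)$ is $S_L$, and it contains $\delta$ and $\sigma(t)$.
So $\delta-\sigma(t)$ comes from $A_0(S_L)$.
The points $\sigma(t)$ and $\sigma(0)$ are rationally equivalent on $\sigma(\Pp^1_L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:A0} and Lemma \ref{l:upper} give $\Tor(X_f)\mid n_d$.
For the converse, suppose that $V(w)$ contains a smooth locally acyclic surface whose group $H^1(F,P)$ has an element of order $n$.
Then $n\mid\Tor(X_f)$ by Proposition \ref{p:brauer} and Lemma \ref{l:spec}.
We check that the surfaces of Section \ref{s:twist} lie in $V(w)$, using Lemma \ref{l:weights} of Appendix \ref{a:weights}.
That lemma also contains the finiteness statement in i).

Assume first that $w_0\geq5$.

\emph{Degree $1$.} If $5i\geq j$, the degree allowed for the coefficient of $x_0^ix_1^j$ is at least $(i-j/5)w_0\geq5i-j$.
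In \eqref{E8}, the index of the coefficient of $x_0^ix_1^j$ is $5i-j$.
Example \ref{ex:node} gives $n=3,4,5$.

\emph{Degree $2$.} We have $w_1\geq0$. If $3i\geq l$, the degree allowed for the coefficient of $x_0^ix_1^jx_2^l$ is at least
\begin{equation}\label{eq:bound}
5(i-l/3)+jw_1 .
\end{equation}
This accommodates every term of \eqref{E6}, so Example \ref{ex:node} gives $n=3$.
In (\ref{eq:folded}), the index of the coefficient of $x_0^ix_1^jx_2^l$ is $\frac92(i-l/3)+\frac j2$.
If $w_1\geq\frac12$, this is at most (\ref{eq:bound}), and Example \ref{ex:four} gives $n=4$.
Otherwise $w=(w_0,0,0)$.
Each $a_j$ in \eqref{E7} multiplies a monomial divisible by $x_0^i$ with $j\leq5i$, so Example \ref{ex:node} gives $n=4$.

\emph{Degree $3$.} We have $w_0+2w_3\geq0$ and $w_1\geq w_2\geq0$.
Together with $w_0\geq5$ this accommodates every term of \eqref{D4}, so Example \ref{ex:node} gives $n=2$.
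If $w_1\geq\frac13$, then (\ref{eq:diagonal}) lies in $V(w)$, because $3w_1\geq1$ and $3w_0\geq8$.
Lemma \ref{l:diagonal} then gives $n=3$.
Otherwise $w=(w_0,0,0,0)$.
Each $a_j$ in \eqref{E6c} multiplies a monomial divisible by $x_0^i$ with $j\leq5i$, so Example \ref{ex:node} gives $n=3$.
This proves i).

For ii), let $d=1$.
If $w_1<0$, then $w_0\geq-5w_1\geq5$ and i) applies. So let $w_1\geq0$.
The weight $(0,0)$ is not admissible, since its surfaces are defined over $\C$.
Hence $V(1,0)\subset V(w)$, and Example \ref{ex:elliptic} gives $n=2,3$.
If $w_0\geq2$, then $V(2,0)\subset V(w)$, and the same example gives $n=4,5$.

It remains to treat $w=(1,1)$.
Let $f_0\in V(2,0)$ be the equation of Example \ref{ex:elliptic} for $n=4$ or $n=5$.
Its two forms are homogeneous polynomials with complex coefficients in
\begin{equation*}
x_0,\quad tx_0,\quad x_1,\quad t^2x_0 .
\end{equation*}
Replacing $t^2x_0$ by $t^2x_0+\tau tx_1$ in these polynomials gives a lift $\tilde f$ of $f_0$ to $R[t]$.
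Over $\Omega(t)$ take the coordinates $\xi=x_0$ and $\eta=tx_0+\tau x_1$.
The four linear forms become $\xi$, $t\xi$, $(\eta-t\xi)/\tau$ and $t\eta$.
So in these coordinates $\tilde f$ lies in $V(1,1)\otimes\Omega$.
By Proposition \ref{p:brauer} and Lemma \ref{l:spec} i), $n$ divides $\vTor(S_{\tilde f})$.
An isomorphism $\Omega\cong\C$ turns $\tilde f$ into a member of $V(1,1)$, and Lemma \ref{l:spec} ii) gives $n\mid\Tor(X_f)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The torsion order divides the degree of a parametrization, and for $d=3$ there is one of degree $6$. This gives i).

Now let $X'$ be a smooth projective variety which is stably birational to $X$, so that $\Tor(X')=n_d$.
The torsion order of the total space of a fibration, if finite, divides the product of those of the base and the generic fibre \cite[Proposition 4.1]{FL}.
So a conic bundle over a rational variety has $\Tor(X')\mid2$.
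If $X'$ is a del Pezzo fibration over $\Pp^1$ of degree $2$, $3$, $4$ or $\geq5$, then $\Tor(X')$ divides $12$, $6$, $4$ or $1$ respectively, by Lemma \ref{l:upper} and the proof of Theorem \ref{thm:A0}.
For degree $>d$, none of these numbers is divisible by $n_d$.
\end{proof}

\appendix
\section{Admissible weights}\label{a:weights}
\begin{lem}\label{l:weights}
Let $w$ be admissible.
\begin{enumerate}[label=\roman*)]
\item If $d=1$, then $w_0+5w_1\geq0$.
\item If $d=2$, then $w_0+3w_2\geq0$, and either $w_1\geq\frac12$ or $w=(w_0,0,0)$.
\item If $d=3$, then $w_0+2w_3\geq0$ and $w_2\geq0$, and either $w_1\geq\frac13$ or $w=(w_0,0,0,0)$.
\end{enumerate}
In particular, only finitely many admissible weights have $w_0<5$.
\end{lem}
\begin{proof}
Choose $f\in V(w)$ such that $S_f$ is smooth of Picard number one.
Put $m=6,4,3$ for $d=1,2,3$.
The inequality $w_0+(m-1)w_d\geq0$ is clear if $w_d\geq0$.
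If $w_d<0$, the coordinate point of $x_d$ lies on $S_f$.
Smoothness at this point forces some monomial $x_ix_d^{m-1}$ to occur in $f_m$, and the inequality follows.
It implies $-w_0/2\leq w_d\leq w_0$, whence the finiteness statement.

For the other claims we use that $S_f$ contains no exceptional curve defined over $F$.
Let $d=2$, $w_1\leq0$ and $w_2<0$.
Then the section $x_0=0$ is $y^2=\gamma^2x_1^4$ with $\gamma\in\C$.
It contains the curve $y=\gamma x_1^2$ of anticanonical degree one, which is a contradiction.

Let $d=3$. If $w_2<0$, then $S_f$ contains the line $x_0=x_1=0$.
If $w_1=w_2=0$ and $w_3<0$, the section $x_0=0$ is given by a binary cubic in $x_1,x_2$ with complex coefficients.
So $S_f$ again contains a line over $F$.
\end{proof}

\section{A class of order four from a graph automorphism}\label{a:four}
We verify Example \ref{ex:four}.
In the family \eqref{E6}, the curve $D$ consists of the two exceptional curves $y=\pm x_1^2$.
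Choose a standard basis $h,e_1,\dots,e_7$ of $P$ in which one of them is $e_7$.
Then $Q=\{K_S,e_7\}^\perp$, and $W$ is the group of isometries of $P$ which fix $K_S$ and $e_7$.

Let $g_1,\dots,g_4\in W$ be the reflections in
\begin{equation*}
e_3-e_4,\qquad e_5-e_6,\qquad h-e_1-e_3-e_5,\qquad h-e_2-e_3-e_4 .
\end{equation*}
Let $g_5=s_{\beta_1}s_{\beta_2}s_{\beta_3}$ for the pairwise orthogonal roots
\begin{equation*}
\beta_1=h-e_1-e_2-e_7,\qquad\beta_2=h-e_3-e_4-e_7,\qquad\beta_3=h-e_5-e_6-e_7 .
\end{equation*}
The intersection matrix of $\beta_1,\beta_2,\beta_3$ with $e_1,e_3,e_5$ is the identity, so $g_5$ is primitive. Moreover
\begin{equation*}
g_5(e_7)=e_7+\beta_1+\beta_2+\beta_3=-K_S-e_7=\iota(e_7).
\end{equation*}
Hence $g_5\in\iota W$, which is the coset containing the graph automorphism of $\mathrm{E}_6$.
The $(-1)$-eigenspace of $g_5$ on $\tfr$ is spanned by $\beta_1-\beta_2$ and $\beta_2-\beta_3$.
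Thus $\sum_j\codim\tfr^{g_j}=4+2=6$.

Let $M$ be spanned by the seven roots above.
In $P/M$, the relations other than $\beta_3=0$ amount to
\begin{gather*}
e_4=e_3,\qquad e_7=e_2,\qquad h=e_2+2e_3,\\
e_1=2e_3-e_2,\qquad e_5=e_6=2e_2-e_3 .
\end{gather*}
The relation $\beta_3=0$ then reads $4(e_2-e_3)=0$. Therefore
\begin{equation*}
P/M\cong\Z\oplus\Z/4\Z .
\end{equation*}
In particular, $M$ has rank $7$. So the invariants of $\Gamma=\langle g_1,\dots,g_5\rangle$ in $P\otimes\C$ are the multiples of $K_S$, and $\tfr^\Gamma=0$.
Proposition \ref{p:twist} now gives the required surface.

\end{document}
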